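\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
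\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Maxwell equations with data on one patch]{Inverse problems for Maxwell equations with data on an arbitrary boundary patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-harmonic Maxwell equations at one frequency on a compact Riemannian $3$-manifold, with input and observation both confined to an arbitrary open piece of the boundary. We prove that these data determine Lipschitz permittivity and permeability, with no condition on the geometry or on the boundary values. For smooth coefficients they also determine the manifold and its conformal class. A counterexample shows that uniqueness up to diffeomorphism fails, even with full data, when permittivity and permeability are allowed to be non-proportional tensors. The main tool is a Carleman estimate for an ultrahyperbolic operator on the product of two manifolds.
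\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of an electromagnetic medium from measurements made at a single frequency on a small part of its boundary. We show that any nonempty open part is enough.

By a \emph{medium} we mean a smooth compact connected oriented Riemannian $3$-manifold $(M,g)$ with boundary, together with complex Lipschitz functions $\eps,\mu$ whose real parts are positive. At frequency $\omega>0$ the fields are $1$-forms $E,H$ with
\begin{equation}\label{maxwell}
*dE=i\omega\mu H,\qquad *dH=-i\omega\eps E .
\end{equation}
An $L^2$ solution has tangential traces $tE,tH\in H^{-1/2}(\partial M)$. For open sets $\Gamma_1,\Gamma_2,\Gamma\subset\partial M$ put
\[
C^{\Gamma_1,\Gamma_2}=\{(tE|_{\Gamma_1},tH|_{\Gamma_2})\,;\ (E,H)\in L^2\text{ solves \eqref{maxwell}},\ \supp(tE)\subset\Gamma_1\}
\]
and $C^\Gamma=C^{\Gamma,\Gamma}$. Resonant frequencies are allowed. The equations are unchanged by the substitution
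\begin{equation}\label{gauge}
(g,\eps,\mu)\mapsto(c^2g,\eps/c,\mu/c),\qquad 0<c\in C^\infty(M).
\end{equation}

With data on the whole boundary, uniqueness for $\eps$ and $\mu$ in Euclidean domains is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. It was extended to $C^1$ coefficients in \cite{CZ} and to Lipschitz coefficients in \cite{Pi}. Kenig, Salo and Uhlmann \cite{KSaU} treated admissible manifolds, which embed conformally in the product of a line and a simple surface. For boundary determination see \cite{JM,HT}. An unknown manifold can be recovered from time domain data \cite{KLS}, which involve all frequencies.

With partial data, uniqueness is known if the inaccessible boundary lies in a plane or a sphere \cite{COS}, or if the coefficients are known near the boundary \cite{BMR}. Chung, Ola, Salo and Tzou \cite{COST} adapted the scalar method of \cite{BU,KSU}. Their theorem assumes that $(M,g)$ is known and admissible, that $\Gamma_1=\partial M$, and that $\Gamma_2$ contains the front face of a limiting Carleman weight. It also assumes that the coefficients are $C^3$ and known to second order on $\partial M$. A version of the preprint \cite{As} states a result with input and observation on roughly complementary sets. Our first theorem removes these restrictions.

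\begin{thm}\label{thmL}
Let $(M,g,\eps_j,\mu_j)$, $j=1,2$, be media, let $\omega>0$, and let $\Gamma\subset\partial M$ be open and nonempty. If $C_1^\Gamma=C_2^\Gamma$, then $\eps_1=\eps_2$ and $\mu_1=\mu_2$ in $M$.
\end{thm}

This applies in particular to every smooth bounded domain in $\R^3$. For smooth coefficients the manifold need not be known.

\begin{thm}\label{thmS}
Let $(M_j,g_j,\eps_j,\mu_j)$, $j=1,2$, be media with $\eps_j,\mu_j\in C^\infty(M_j)$, and let $\omega>0$. Let $\Gamma$ be a nonempty open subset of both boundaries, the two copies being identified by an orientation preserving diffeomorphism. If $C_1^\Gamma=C_2^\Gamma$, then there are an orientation preserving diffeomorphism $F:M_1\to M_2$ and a positive $c\in C^\infty(M_1)$ with
\[
F|_\Gamma=\mathrm{id},\qquad F^*(g_2,\eps_2,\mu_2)=(c^2g_1,\eps_1/c,\mu_1/c).
\]
\end{thm}

Both theorems apply to $C^{\Gamma_1,\Gamma_2}$ whenever $\Gamma=\Gamma_1\cap\Gamma_2$ is nonempty. They can fail for disjoint sets; see Section \ref{sec:counter}.

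Theorem \ref{thmS} covers anisotropic media whose permittivity and permeability are proportional positive definite tensors. One might expect uniqueness up to diffeomorphism for arbitrary pairs of such tensors. This is false.

\begin{thm}\label{thmC}
For every $\omega>0$ there are smooth real symmetric matrix functions $\eps,\mu$ on the unit ball of $\R^3$, equal to the identity near the boundary and arbitrarily close to it in $C^\infty$, which are not proportional and have the same full Cauchy data set as $\eps=\mu=I$.
\end{thm}

A change of variables preserves proportionality, so these media are not equivalent to the vacuum. We do not determine the full ambiguity for general tensors, and we do not treat coefficients rougher than Lipschitz.

The closest work to Theorems \ref{thmL} and \ref{thmS} is in two recent preprints of OpenAI. They recover a smooth metric \cite{OA1}, and a smooth metric with a unitary connection \cite{OA2}, from zero frequency Dirichlet-to-Neumann data on one patch. The outline of our proof is theirs. The mixed Green kernel, its continuation to the outside of a shrinking tube around the diagonal, the transfer of solutions by its flux, and the gain obtained from second moments all appear in \cite{OA1}. The use of the conformal Killing operator to control matrix valued first moments appears in \cite{OA2}. The identification of points by the values of solutions goes back to \cite{LU,LLS}. We prove everything that we use from this outline.

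The theorems of \cite{OA1,OA2} do not apply to \eqref{maxwell}. Reduction to a second order system produces a non-selfadjoint matrix potential and, as observed in \cite{COST}, only part of the Cauchy data of that system. Our main new ingredient is Proposition \ref{carleman}, which takes the place of the spherical harmonic estimates of \cite{OA1}. It rests on two facts: a Riemannian distance function is characteristic for $\Delta_x-\Delta_y$, and it is convex when the curvature is negative. Ultrahyperbolic Carleman estimates have a long history in inverse problems \cite{Am}, and curvature enters ours much as it enters the Pestov identity. The proof is an integration by parts, and the estimate is strong enough to handle Lipschitz coefficients.

\section{Reduction to Green kernels}\label{sec:red}

We prove Theorems \ref{thmL} and \ref{thmS} together, as case (L) and case (S). In case (S) we use \eqref{gauge} to arrange that
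\begin{equation}\label{norm}
|\eps_j\mu_j|=1 .
\end{equation}
An \emph{isomorphism} is an orientation preserving isometry between open sets which preserves $\eps$ and $\mu$. Unless otherwise indicated, $\|\cdot\|_X$ is the norm of $L^2(X)$.

For $u=(E,H)$ and a pair of $2$-forms $f=(f_1,f_2)$ write
\[
\cM u=(dH+i\omega\eps *E,\ dE-i\omega\mu *H),\qquad (u|f)=\int E\wedge f_1+H\wedge f_2 .
\]
The operator $\cM$ is symmetric for this bilinear pairing on fields with $tE=0$. The system \eqref{maxwell} is $\cM u=0$, or equivalently
\[
\curl u=\cA u,\qquad \curl=*d,\qquad \cA=i\omega\begin{pmatrix}0&\mu\\-\eps&0\end{pmatrix}.
\]
A solution for the $j$th medium will be called a \emph{$j$-solution}. Solutions satisfy $\delta(\eps E)=\delta(\mu H)=0$. Hence, for every smooth metric conformal to $g$,
\begin{equation}\label{dirac}
(d+\delta)u=Vu,\qquad V\in L^\infty_{loc}.
\end{equation}
By ellipticity $u\in W^{1,6}_{loc}$, and on small balls
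\begin{equation}\label{interior}
\sup_{B_r}|u|+r^{1/2}[u]_{C^{1/2}(B_r)}\le Cr^{-3/2}\|u\|_{B_{2r}} .
\end{equation}
For smooth coefficients the corresponding estimates hold for all derivatives.

We need two local lemmas, which are proved in the appendix. Call a smooth real function $\psi$ a \emph{Carleman weight} if $d\psi\ne0$ and, in some metric conformal to $g$, the Hessian of $\psi$ has positive trace on every $2$-plane containing $\nabla\psi$. For nonempty open sets $X_0\subset X$ and $x\in X$, let $\alpha_{X_0,X}(x)$ be the supremum of those $\alpha\in[0,1]$ for which there are a constant $C$ and a neighborhood $X'$ of $x$ with
\[
\|u\|_{X'}\le C\|u\|_{X_0}^{\alpha}\|u\|_X^{1-\alpha}\quad\text{for all solutions }u\in L^2(X).
\]
This function is lower semicontinuous and equals $1$ on $X_0$.

\begin{lemma}\label{small}
{\rm(a)} Let $\chi\in C_c^\infty(X)$ be supported in a chart, and let $\psi$ be a Carleman weight near $\supp\chi$. If $\psi\le1$ on $\supp\chi$ and $\psi\le0$ on $\supp d\chi\setminus X_0$, then $\alpha_{X_0,X}\ge\psi$ in the interior of $\{\chi=1\}$.

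{\rm(b)} If $X$ is connected then $\alpha_{X_0,X}>0$; in particular unique continuation holds. If $X_0\Subset X$ is a coordinate ball then $\alpha_{X_0,X}=1$ on $\overline X_0$.
\end{lemma}

\begin{lemma}\label{localsol}
Take coordinates centered at an interior point, with $g(0)=I$. For harmonic polynomials $\phi_1,\phi_2$ and small $r$ there are solutions $u_r$ in $\{|x|<r\}$ whose components satisfy $u_r(r\,\cdot)\to(\nabla\phi_1,\nabla\phi_2)$ as $r\to0$, locally uniformly in the unit ball. For smooth coefficients all derivatives converge as well.
\end{lemma}

Now assume $C_1^\Gamma=C_2^\Gamma$. Let $\Gamma'\Subset\Gamma$ be one disc, or two discs with disjoint closures. Using boundary normal coordinates for $g_j$, push $\Gamma'$ slightly outward. This gives smooth manifolds $\hat M_j\supset M_j$ with a common open cap $U_0$. Extend the first medium to $\hat M_1$, keeping its regularity and, in case (S), the condition \eqref{norm}. Give $\hat M_2$ the same coefficients on $U_0$; for the moment they may jump across $\Gamma'$. Choose balls $B_0,B_1$ with disjoint closures in one component of $U_0$, and put $\Omega_j=\operatorname{int}\hat M_j\setminus\overline B_0$.

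\begin{lemma}\label{green}
There is a symmetric operator $S$ of finite rank, with kernel supported in $\overline B_0\times\overline B_0$, such that for $j=1,2$ and $f\in L^2$ the problem
\[
(\cM_j+S)u=f\ \text{ in }\hat M_j,\qquad tE=0\ \text{ on }\partial\hat M_j
\]
has a unique $L^2$ solution $u=G_jf$. The operators $G_j$ are bounded and symmetric. If $f$ is supported in $U_0$, then $G_1f=G_2f$ in $U_0$.
\end{lemma}

\begin{proof}
With this boundary condition $\cM_j$ is Fredholm of index zero. Indeed, eliminating $H$ leads to the form $\int\mu^{-1}\langle dE,dE'\rangle-\omega^2\eps\langle E,E'\rangle$ on $\{E\,;\,E,dE\in L^2,\ tE=0\}$. Split this space into the closed forms and their orthogonal complement for some smooth metric. The complement embeds compactly in $L^2$ by Gaffney's inequality. So the form is a compact perturbation of a block diagonal form, with blocks that are invertible by the Lax--Milgram lemma.

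A solution which vanishes in $B_0$ vanishes everywhere. The interface is no obstacle, since a solution that vanishes on one side also solves the system with coefficients extended from the other side. Thus a basis $e_a$ of $\ker\cM_1$ has a dual family $f_a$ supported in $\overline B_0$. Let $S_1u=\sum(u|f_a)f_a$. If $(\cM_1+zS_1)u=0$ with $z\ne0$, pairing with $e_a$ gives $(u|f_a)=0$ for all $a$. Hence $u\in\ker\cM_1$, and then $u=0$. The same construction for $\cM_2+S_1$ gives $S_2$. We take $S=S_1+zS_2$ with $z\neq0$ small.

Let $f$ be supported in $U_0$. The restriction of $G_1f$ to $M_1$ is a solution with $\supp(tE)\subset\overline{\Gamma'}$, so there is a $2$-solution on $M_2$ with the same data in $C^\Gamma$. Glue it to $G_1f|_{U_0}$. The tangential traces match, so the glued field solves the problem on $\hat M_2$ and equals $G_2f$.
\end{proof}

\begin{remark}
Smooth inputs already determine $C^\Gamma$. By the Fredholm property the possible inputs form a closed subspace of finite codimension in the trace space, and $tH$ depends continuously on the input modulo a fixed finite dimensional space. A dense subspace meets a closed subspace of finite codimension densely, so every input supported in $\Gamma$ is a limit of smooth ones supported in $\Gamma$. For $C^3$ coefficients smooth inputs give $H^2$ solutions. Hence Theorem \ref{thmL} contains the results of \cite{COST}, which are stated for $H^2$ solutions.
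\end{remark}

The next lemma is also proved in the appendix.

\begin{lemma}\label{boundary}
In the interior of $\hat M_2$, the extended coefficients are locally Lipschitz in case {\rm(L)}. In case {\rm(S)} they are smooth, and so is the metric.
\end{lemma}

Write $G_jf(x)=(G_j(x,\cdot)|f)$. Off the diagonal of $\Omega_j\times\Omega_j$ the kernel is a $j$-solution in each variable. Applying \eqref{interior} in both variables and using the $L^2$ bound gives, on compact sets,
\begin{equation}\label{Gbound}
|\nabla^lG_j(x,y)|\le C_l\dist(x,y)^{-3-l},
\end{equation}
for $l=0$ in case (L) and for all $l$ in case (S). If $u$ is a $j$-solution near the support of $\chi\in C_c^\infty(\Omega_j)$, then
\begin{equation}\label{reproduce}
G_j\cM_j(\chi u)=\chi u,\qquad \cM_j(\chi u)=(d\chi\wedge H,\ d\chi\wedge E).
\end{equation}
Both uniqueness theorems will follow from a local statement.

\begin{prop}\label{local}
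Let $F$ be an isomorphism from a geodesic ball $B\Subset\Omega_1$ onto a geodesic ball $F(B)\Subset\Omega_2$, with radius below the injectivity radii, such that $F^*G_2=G_1$ on $B\times B$. For each $p\in\partial B$ there is a geodesic ball $B'\subset B$, tangent to $\partial B$ at $p$, such that $F|_{B'}$ extends to an isomorphism on a larger concentric ball. In case {\rm(L)}, both $F$ and its extension are understood to be the identity.
\end{prop}

\section{Carleman estimates and the mixed kernel}\label{sec:carleman}

We work under the hypotheses of Proposition \ref{local}. Let $B'$ have small radius $\tau$ and center $q$. Use normal coordinates $w$ at $q$ and at $F(q)$, matched by $dF$, and set
\[
x=\tau w/|w|^2,\qquad \hat g_j=\tau^{-2}|x|^4g_j,\qquad \varphi=1-|x|^2 .
\]
The two media and their Green kernels agree where $|x|>1$. Since $g_j=I+O(|w|^2)$ in the coordinates $w$, in the coordinates $x$ we have, uniformly in $\tau$,
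\begin{equation}\label{flat}
\partial^\gamma(\hat g_j-I)=O(\tau^2|x|^{-2-|\gamma|}).
\end{equation}
Let $O=\{3/5<|x|<3/2\}$ and $O'=\{1/2\le|x|\le2\}$. For $N\ge200$, $k\ge1$ and $0<\theta\le1/10$ define on $O'$
\begin{equation}\label{R}
R=R_k=\Big(\frac{\log(1+e^{k(\varphi-\theta)})}{kN}\Big)^N,\qquad \lambda=\frac{d}{d\varphi}\log R .
\end{equation}
As $k\to\infty$, $R$ decreases to $((\varphi-\theta)_+/N)^N$. The function $\log\log(1+e^z)$ is concave, its first derivative is comparable to $(1+z_+)^{-1}$, and its $l$th derivative is $O((1+z_+)^{-l})$. So $\log R$ is concave in $\varphi$, and with absolute constants
\begin{equation}\label{Rbounds}
R\le(2/N)^N,\qquad cN\le\lambda\le R^{-1/N},\qquad|\partial^\gamma\log R|\le C_\gamma\lambda^{|\gamma|}\quad(|\gamma|\ge1).
\end{equation}
In particular $R$ and $\lambda$ change by bounded factors over distances $c/\lambda$.

In case (S) let $e=(\hat g_1-\hat g_2,\ \eps_1-\eps_2,\ \mu_1-\mu_2)$, and say that $k$ is \emph{permitted} if $|e|\le R_k^4$ on $O'$. In case (L) every $k$ is permitted. Given $N$, we take $\tau$ so small that for all $\theta$
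\begin{equation}\label{thick}
R\ge100\sqrt\tau\quad\text{if }k=1\text{ or }|x|\le4/5 .
\end{equation}
In case (S) the field $e$ vanishes for $\varphi\le0$ and is $O(\tau)$ in every $C^l(O')$. So we may also require that $k=1$ be permitted and that
\begin{equation}\label{eflat}
|e|\le\tfrac12(\varphi_+/2N)^{4N}.
\end{equation}
The purpose of this section is to prove the following theorem.

\begin{thm}\label{transfer}
Fix $N$ sufficiently large and then $\tau$ sufficiently small. For every $\theta$, every permitted $k$ and every $x\in O$ there is a linear map $T_x$, defined on $2$-solutions near the closed ball with center $x$ and radius $r_k(x)=\min(R(x)/4,5\sqrt\tau)$, with the following properties.
\begin{enumerate}
\item[(a)] The field $Tu:x\mapsto T_xu$ is a $1$-solution where it is defined. Its values do not depend on $k$ or $\theta$, and $Tu=u$ for $|x|>1$.
\item[(b)] For $2$-solutions $u$ in $B(x,3R(x))$ one has
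\[
|T_xu-u(x)|\le R(x)^{5/2}m(x)\sup_{B(x,3R(x))}|u| .
\]
The norm of $m$ in $L^2(\{3/4<|x|<3/2\})$ is at most $C$ in case {\rm(S)}, and at most $CR_\circ^{-5/2}$ in case {\rm(L)}. Here $R_\circ$ is the value of $R$ on the unit sphere, and $C$ does not depend on $k$ or $\theta$.
\end{enumerate}
\end{thm}

In the proof, $C$ and $c$ are independent of $N,\tau,k,\theta$, while $C_\tau$ may depend on $N$ and $\tau$. The symbol $o(1)$ denotes a quantity tending to zero as $N\to\infty$, uniformly in the other parameters.

\subsection{Continuation of product solutions}

A \emph{product solution} is a double form $K(x,y)\in L^2_{loc}$ which is a $1$-solution in $x$ and a $2$-solution in $y$. Arguing in one variable at a time, one sees that product solutions are continuous and have the unique continuation property. The first lemma uses the common basis method; compare \cite{Ze} and \cite[Section 3]{OA1}.

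\begin{lemma}\label{cross}
Let $X_0\subset X\subset\Omega_1$ and $Y_0\subset Y\subset\Omega_2$ be nonempty open sets, with $X$ connected. Let $K$ be a square integrable product solution on $(X\times Y_0)\cup(X_0\times Y)$. Then there is a product solution on $\{\alpha_{X_0,X}(x)+\alpha_{Y_0,Y}(y)>1\}$ which equals $K$ on $X\times Y_0$.
\end{lemma}

\begin{proof}
Let $\cH$ be the Hilbert space of $1$-solutions in $L^2(X)$. The quadratic form $\|u\|_{X_0}^2$ defines an injective positive contraction on $\cH$. Let $\cH_n$, $n\ge0$, be its spectral subspace for $(4^{-n-1},4^{-n}]$. These spaces are mutually orthogonal both in $L^2(X)$ and in $L^2(X_0)$. For $y\in Y$, let $K_n(\cdot,y)$ be the element of $\cH_n$ whose restriction to $X_0$ is the orthogonal projection of $K(\cdot,y)$ onto $\cH_n|_{X_0}$. Then $K_n$ is a product solution on $X\times Y$, and
\[
\|K_n\|_{X\times Y}\le C2^n,\qquad\|K_n\|_{X\times Y_0}\le C,\qquad \sum K_n=K\ \text{ on }X\times Y_0 .
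\]
Suppose the exponents $\alpha,\beta$ are valid on $X',Y'$. By H\"older's inequality,
\[
\|K_n\|_{X'\times Y'}\le C2^{-n\alpha}\|K_n\|_{X\times Y'}\le C2^{n(1-\alpha-\beta)} .
\]
So the series converges on $X'\times Y'$ if $\alpha+\beta>1$.
\end{proof}

\begin{defn}
A smooth real function $\rho(x,y)$ is \emph{pseudoconvex} at a point if, at that point, $d_x\rho\ne0$, $d_y\rho\ne0$ and $\Hess_{h_1\oplus h_2}\rho\ge Q_1\oplus Q_2$. Here $h_j$ is some metric conformal to $g_j$, and $Q_j$ is a quadratic form with positive $h_j$-trace on every $2$-plane.
\end{defn}

\begin{lemma}\label{hartogs}
If $\rho$ is pseudoconvex at $z$, then a product solution on $\{\rho>\rho(z)\}$ near $z$ extends to a neighborhood of $z$.
\end{lemma}

\begin{proof}
Take $h_j$-normal coordinates with $z=0$, and assume $\rho(0)=0$. Let $\phi_j$ be the sum of the $j$th linear part of $\rho$ and $\frac12Q_j-\eta|\cdot|^2$. For small $\eta$ and $b$, the functions $\psi_j=\phi_j-\eta|\cdot|^2$ are Carleman weights on the closed balls of radius $b$, and there
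\[
\rho\ge\phi_1(x)+\phi_2(y)+\tfrac\eta2(|x|^2+|y|^2),\qquad\psi_j\le\phi_j-2c\phi_j^2 .
\]
For $a\ll\eta b^2$ let $X=\{|x|<b,\ \phi_1>-a\}$ and $X_0=\{|x|<b,\ \phi_1>a\}$. Define $Y,Y_0$ in the same way from $\phi_2$. The closure of $(X\times Y_0)\cup(X_0\times Y)$ lies in $\{\rho>0\}$.

Choose $\chi\in C_c^\infty(X\cap\{\phi_1<a+a^3\})$ equal to $1$ near $\{|x|\le b/2,\ -a+a^3\le\phi_1\le a\}$. For small $a$ we have $\psi_1\le a-ca^2$ on $\supp\chi$, and $\psi_1\le-a-ca^2$ on $\supp d\chi\setminus X_0$. Apply Lemma \ref{small}(a) to $(\psi_1+a+ca^2)/2a$. It gives $\alpha_{X_0,X}>1/2$ on a segment $I_1$ that runs from $0$ into $X_0$ in the direction $\nabla\phi_1(0)$, since $\psi_1\ge0$ on this segment. We get a segment $I_2$ in the same way.

Lemma \ref{cross} now gives a product solution near $I_1\times I_2$ which equals the given one in $X_0\times Y_0$. The set $(I_1\times I_2)\setminus\{0\}$ is connected and lies in $\{\rho>0\}$. By unique continuation the two solutions agree on $\{\rho>0\}$ near $0$.
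\end{proof}

\begin{lemma}\label{sweep}
Let $\cW\subset\cN$ be open sets, let $\rho\in C^\infty(\cN)$, and suppose that $Z=\{\rho\ge\ell_0\}\setminus\cW$ is compact. Suppose that $\rho$ is pseudoconvex at each point of $Z$, and that near each such point there is a vector field $v$ with $v\rho>0$ whose local forward flow preserves $\cW$. Then every product solution $K$ on $\cW$ extends to $\cW\cup\{\rho>\ell_0\}$.
\end{lemma}

\begin{proof}
Put $\cW^\ell=\cW\cup\{\rho>\ell\}$ for $\ell\ge\ell_0$. This equals $\cW$ for large $\ell$. Extensions to $\cW^\ell$ are unique: otherwise $\rho$ would attain a maximum on the support of a difference, contrary to unique continuation. So there is a least $\ell\ge\ell_0$ for which $K$ extends to $\cW^\ell$.

Suppose $\ell>\ell_0$. At each point $z$ of the compact set $Z\cap\{\rho=\ell\}$, Lemma \ref{hartogs} gives a local extension $K_z$ from $\{\rho>\ell\}$. It also equals $K$ on $\cW$ near $z$, by unique continuation along the flow lines of $v$. By compactness we may take each $K_z$ to be defined, and to agree with $K$, on $B(z,3\eta)$ for a fixed $\eta$. If $B(z,\eta)$ meets $B(z',\eta)$, then $K_z=K_{z'}$ on the second ball, since they agree on its intersection with $\{\rho>\ell\}$. So the $K_z$ glue on the smaller balls. Together with $\cW^\ell$ these balls cover $\cW^{\ell'}$ for some $\ell'<\ell$, which is a contradiction.
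\end{proof}

\subsection{Construction of the mixed kernel}

The \emph{mixed kernel} is $K(x,y)=G_1(x,y)$ for $y\in F(B)$ and $K(x,y)=G_2(x,y)$ for $x\in B$, where $B$ is identified with $F(B)$ and $x\ne y$. The two definitions agree on the overlap, and $K$ is a product solution.

\begin{lemma}\label{first}
For small $\tau$ there is a product solution on
\[
\{1/4<|x|,|y|<3,\ x\ne y\,;\ |x|>1\text{ or }|x-y|>5\sqrt\tau\}
\]
which equals $G_2$ for $|x|>1$.
\end{lemma}

\begin{proof}
Fix a small $r_0$, independent of $\tau$. Let $X=\{r_0/2<\dist(\cdot,p)<3r_0\}$ and $X_0=X\cap B$. Let $Y$ be the ball of radius $r_0/4$ about $F(p)$, and let $Y_0\Subset Y$ be a ball in $F(B)$ tangent to the boundary at $F(p)$. By Lemmas \ref{small}(b) and \ref{cross}, $K$ extends from $X\times Y_0$ to a neighborhood of $X\times\{F(p)\}$. The same holds with the variables exchanged. These neighborhoods do not depend on $\tau$.

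Put $a=\tau/r_0$ and $\cN=\{a/2<|x|,|y|<3,\ x\ne y\}$. For small $\tau$ we have thus defined $K$ consistently on the subset $\cW$ of $\cN$ where
\[
\max(|x|,|y|)>1\qquad\text{or}\qquad\min(|x|,|y|)<a<\sqrt\tau<\max(|x|,|y|).
\]
We apply Lemma \ref{sweep} with
\[
\rho=|x-y|+\sqrt\tau\,(|x|^{1/2}+|y|^{1/2}),\qquad\ell_0=5\sqrt\tau .
\]
On $Z$ we have $|x|,|y|\le1$, hence $|x-y|\ge3\sqrt\tau$, hence $|x|,|y|\ge a$. So $Z$ is compact. For the flow we dilate $y$ if $|x|=a$, dilate $x$ if $|y|=a$, and dilate both variables otherwise.

On $Z$ the partial gradients of $\rho$ have length $1+O(\sqrt{r_0})$. Since $|x-y|$ is convex, \eqref{flat} gives $\Hess_{\hat g_1\oplus\hat g_2}\rho\ge Q_1\oplus Q_2$, where in a polar frame
\[
Q_1=\sqrt\tau\,|x|^{-3/2}\big(\operatorname{diag}(-\tfrac14,\tfrac12,\tfrac12)-Cr_0^{3/2}I\big),
\]
and likewise for $Q_2$. So $\rho$ is pseudoconvex on $Z$ if $r_0$ is small.
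\end{proof}

We continue to write $K$ for this product solution. To bring it closer to the diagonal we use the metrics $h_j=R^{-2}\hat g_j$. From now on
\[
\rho=\dist_{h_2}(x,y),\qquad\kappa=\lambda R^2,\qquad\cT=\{x\in O,\ R/100<|x-y|<4R^{1/4}\},
\]
where $R$ and $\lambda$ are evaluated at $x$, and $k$ is permitted. In case (S), interpolation between $|e|\le R^4$ and a bound in $C^{400}$, on balls of radius $R^{1/100}$, gives for large $N$
\begin{equation}\label{ederiv}
|\partial^\gamma e|\le R^{3.9}\qquad(|\gamma|\le3)
\end{equation}
within distance $1/20$ of $O$. So in both cases $h_1-h_2$ and its first three covariant derivatives are $O(R^3)=o(\kappa)$, measured with $h_2$.

\begin{lemma}\label{geometry}
For large $N$, the function $\rho$ is smooth and pseudoconvex on $\cT$, and $\rho=(1+o(1))|x-y|/R$. With all operations taken in $h_2\oplus h_2$, the following hold.
\begin{enumerate}
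\item[(a)] In each variable separately, $\Hess\rho=\rho^{-1}(h_2-d\rho^2+o(1))$. Also $|\nabla^l\rho|\le C$ for $1\le l\le3$.
\item[(b)] $\Hess\rho((\xi,\eta),(\xi,\eta))\ge c\kappa\rho(|\xi^\perp|^2+|\eta^\perp|^2)$, where $\perp$ denotes the part orthogonal to the geodesic from $x$ to $y$.
\item[(c)] The function $b=(\Delta_x-\Delta_y)\rho$ satisfies $b^2+|\nabla b|=o(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x_0$, multiply $h_2$ by the constant $(\lambda R)(x_0)^2$, and use the coordinates $\lambda(x_0)(x-x_0)$. By \eqref{Rbounds} the resulting metrics are uniformly positive and bounded in $C^\infty$ on a fixed ball. Pairs $(x_0,y)\in\cT$ are at distance $O(\lambda R^{1/4})=o(1)$ in these metrics. This proves smoothness, the formula for $\rho$, and (a).

In the rescaled metric, $2\rho b=(\Delta_x-\Delta_y)\rho^2$ is smooth across the diagonal. It is $O(\rho^2)$, because each Laplacian of $\rho^2$ is $6+O(\rho^2)$. It is also odd under exchange of $x$ and $y$, so it vanishes to third order. Scaling back gives $|b|\le C(\lambda R)^3\rho^2$ and $|\nabla b|\le C(\lambda R)^3\rho$. Since $R\rho\le CR^{1/4}$, this proves (c).

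Write $h_2=e^{2f}\hat g_2$ with $f=-\log R$. The sectional curvature of a plane $\Pi$ is
\[
R^2\big(\sec_{\hat g_2}(\Pi)-\tr_\Pi\Hess_{\hat g_2}f+|(df)|_\Pi|^2-|df|^2\big).
\]
The function $f$ is convex in $|x|^2$ with derivative $\lambda$, so $\Hess_{\hat g_2}f\ge\lambda\hat g_2$. Hence the curvature is at most $-\kappa$. Let $J$ be the normal Jacobi field with end values $\xi^\perp,\eta^\perp$. By the second variation formula, the left side of (b) is at least $\int_0^\rho(|J'|^2+c\kappa|J|^2)$. Since $\kappa\rho^2\le1$, this proves (b). Replacing $h_2$ by $h_1$ in the first factor changes the Hessian by $o(\kappa)$, so $\rho$ is pseudoconvex.
\end{proof}

\begin{lemma}\label{second}
For every permitted $k$, the kernel $K$ extends to
\[
\cW_k=\{x\in O,\ 0<|x-y|<1/10\,;\ |x|>1\text{ or }|x-y|>r_k(x)\}.
\]
\end{lemma}

\begin{proof}
For $k=1$ this follows from Lemma \ref{first} and \eqref{thick}. All values below a permitted value are permitted. So it suffices to pass from $k$ to a permitted $k'>k$ with $R_{k'}\ge R_k/2$. Apply Lemma \ref{sweep} with $\rho$ and $\cN=\cT$ defined by $k'$, with $\cW=\cW_k\cap\cT$, and with $\ell_0=1/8$. On $Z$ we have $R_{k'}/10\le|x-y|\le R_{k'}/2$, and $4/5\le|x|\le1$ by \eqref{thick}. So $Z$ is compact. For the flow we fix $x$ and move $y$ radially away from it. Finally $\cW_{k'}\subset\cW_k\cup\{\rho>1/8\}$.
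\end{proof}

We can now define
\[
T_xu=(K(x,\cdot)\,|\,\cM_2(\chi u)),
\]
where $\chi$ is a cutoff equal to $1$ near $\overline B(x,r_k(x))$ and supported in a ball of radius less than $1/10$ on which $u$ is defined. Since $K(x,\cdot)$ is a $2$-solution, this does not depend on $\chi$. The same $\chi$ serves for nearby $x$, so $Tu$ is a $1$-solution. Kernels for different $k,\theta$ agree on their common annuli by unique continuation in $y$. Together with \eqref{reproduce}, this proves Theorem \ref{transfer}(a).

\subsection{The Carleman estimate}

Let $s=(\rho-1)_+$. Write $\hat\Delta_x$ and $\hat\Delta_y$ for the scalar Laplacians of $\hat g_1$ and $\hat g_2$.

\begin{prop}\label{carleman}
Let $N$ be large. If $f$ is smooth on $\{s>0\}$ and vanishes outside a compact subset of $\cT$, then
\[
N\int R^{-2}s^2|f|^2\,dx\,dy\le C\int s^4\big(|\hat\Delta_xf|^2+|\hat\Delta_yf|^2\big)\,dx\,dy .
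\]
\end{prop}

No condition is imposed on $f$ at the inner boundary $\rho=1$.

\begin{proof}
We may take $f$ real. The proof works equally for $(\rho-1-\eta)_+$ with $0<\eta<1$, so by monotone convergence we may assume that $f$ is smooth up to $s=0$. Let $v=R(x)^{1/2}R(y)^{1/2}f$. With Laplacians and volume taken in $h_1\oplus h_2$, put
\[
I=\int\kappa\rho\,(sv^2+s^3|\nabla v|^2),\qquad J=\int s^4(|\Delta_xv|^2+|\Delta_yv|^2).
\]
We first show that $I\le CJ$.

\emph{Transversal derivatives.} Consider the metric $h_1\oplus(-|d_x\rho|_{h_1}^{-2}h_2)$, of signature $(3,3)$. Let $\Box$ be its Laplacian and $\tilde\nabla$ its gradient, and write $[a,a']=da(\tilde\nabla a')$. By construction $[\rho,\rho]=0$. This metric differs from $h_2\oplus(-h_2)$ by $O(R^3)$, together with two derivatives. So Lemma \ref{geometry}(c) holds for $b=\Box\rho$.

Put $z=s^2v$ and $Az=2[\rho,z]+bz$. Because $[\rho,\rho]=0$, we have $s^2\Box v=\Box z-2s^{-1}Az$. For $\Phi=2\log s$ we have $2s^{-1}Az=2[\Phi,z]+z\Box\Phi$. Using the volume and Hessian of the indefinite metric, integration by parts gives
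\[
-2\int\Box z\,(2[\Phi,z]+z\Box\Phi)=\int4\Hess\Phi(\tilde\nabla z,\tilde\nabla z)+2z[z,\Box\Phi].
\]
The boundary terms are $O(s)$ and so vanish. Inserting $\Hess\Phi=2s^{-1}\Hess\rho-2s^{-2}d\rho^2$ and $\Box\Phi=2s^{-1}b$, we obtain
\begin{multline}\label{identity}
\int s^4(\Box v)^2=\int(\Box z)^2+2s^{-2}\big((Az)^2+bzAz\big)\\
+8s^{-1}\Hess\rho(\tilde\nabla z,\tilde\nabla z)+4s^{-1}z[z,b].
\end{multline}
The second term on the right is at least $-b^2s^2v^2/2$. The last is bounded in absolute value by $C|\nabla b|\rho(sv^2+s^3|\nabla v|^2)$. By Lemma \ref{geometry}(b), the third is at least
\[
c\kappa\rho s^3(|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2)-CR^3(sv^2+s^3|\nabla v|^2).
\]
The left side of \eqref{identity} is at most $CJ+o(1)I$. Hence
\begin{equation}\label{transversal}
\int\kappa\rho s^3(|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2)\le CJ+o(1)I .
\end{equation}

\emph{Radial derivatives.} Fix one variable and work in the other. The Rellich identity for the field $Y=\rho s^4\nabla\rho$ is
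\[
\int(Yv)\Delta v=\int\tfrac12(\dv Y)|\nabla v|^2-\langle\nabla_{\nabla v}Y,\nabla v\rangle .
\]
By Lemma \ref{geometry}(a), the squared radial derivative occurs on the right with coefficient $-2\rho s^3+s^4/2$, up to errors $o(1)\rho s^3|\nabla v|^2$. So the integrand is at most $-\rho s^3|\nabla v|^2+C\rho s^3|\nabla^\perp v|^2$. By the Cauchy--Schwarz inequality,
\[
\int\rho s^3|\nabla v|^2\le C\int\rho s^3|\nabla^\perp v|^2+C\int\rho s^5|\Delta v|^2 .
\]
Also $\dv(\rho s^2\nabla\rho)\ge\rho s$, which gives the Hardy inequality $\int\rho sv^2\le C\int\rho s^3|\nabla v|^2$. Multiply these inequalities by the value of $\kappa$ at the fixed variable, and integrate in that variable. Since $\kappa(x)$ and $\kappa(y)$ are comparable and $\kappa\rho s\le1$, \eqref{transversal} gives $I\le CJ+o(1)I$. Thus $I\le CJ$.

\emph{Return to $\hat g_j$.} In dimension three
\[
\Delta_{h_j}(R^{1/2}f)=R^{5/2}\big(\Delta_{\hat g_j}-R^{1/2}\Delta_{\hat g_j}(R^{-1/2})\big)f,
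\]
and the potential here is $O(\lambda^2)$. The volume of $h_1\oplus h_2$ is comparable to $R^{-6}dx\,dy$. Therefore
\[
\int\lambda R^{-2}s^2f^2\,dx\,dy\le C\int s^4(|\hat\Delta_xf|^2+|\hat\Delta_yf|^2+\lambda^4f^2)\,dx\,dy .
\]
Since $s^2\lambda^4=o(R^{-2})$ and $\lambda\ge cN$, the proposition follows.
\end{proof}

\subsection{Estimate for the transfer}

\begin{proof}[Proof of Theorem \ref{transfer}(b)]
Let $W=K-G_2$. It is a $2$-solution in $y$, and it vanishes for $|x|>1$. Let $n(x)$ be the $L^2$ norm of $W(x,\cdot)$ on $\{2R<|x-y|<3R\}$. We claim that
\begin{equation}\label{Tn}
|T_xu-u(x)|\le C\tau R^{3/2}n(x)\sup_{B(x,3R)}|u| .
\end{equation}
Take $d\chi=O(R^{-1})$ supported in this annulus. By \eqref{reproduce}, $T_xu-u(x)$ is a sum of integrals $\int W\wedge d\chi\wedge u$, formed from the electric and magnetic parts. In our coordinates $2$-solutions satisfy $|du|\le C\tau|u|$. The Poincar\'e homotopy formula therefore gives $u=d\phi+\tilde u$, with $|\phi|\le CR\sup|u|$ and $|\tilde u|\le C\tau R\sup|u|$. Integrating the term containing $d\phi$ by parts and using $|d_yW|\le C\tau|W|$ proves \eqref{Tn}.

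Next, $K(x,y)=T_xG_2(\cdot,y)$ for $x\in O$ and $r_k(x)<|x-y|<1/10$. Indeed, both sides are product solutions on this connected set, and they agree for $|x|>1$. In our coordinates \eqref{Gbound} reads $|G_2|\le C\tau^{-1}|x-y|^{-3}$. So \eqref{Tn} implies
\begin{equation}\label{decay}
|W(x,y)|\le CR^{3/2}n(x)|x-y|^{-3}\qquad\text{for }|x-y|\ge6R .
\end{equation}

Subtract the equations \eqref{dirac} for $K$ and $G_2$. In the metric $\hat g_1$ this gives $|(d+\delta)_xW|\le C|W|+\cF$, where $\cF=0$ for $|x|>1$. For $|x|\le1$, by \eqref{Gbound} and \eqref{ederiv}, we may take
\[
\cF=C_\tau|x-y|^{-3}\ \text{ in case (L)},\qquad\cF=C_\tau R^{3.9}|x-y|^{-4}\ \text{ in case (S)}.
\]
Since $s\le C|x-y|/R$, integration in $y$ yields
\begin{equation}\label{source}
\int_\cT R^{-2}s^2\cF^2\le C_\tau R_\circ^{-5}\ \text{ in case (L)},\qquad\int_\cT R^{-2}s^2\cF^2\le C_\tau\ \text{ in case (S)}.
\end{equation}

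In case (L) the kernel $W$ need not have second derivatives, so we regularize it. We do this in both cases. Let $\chi=\chi_1(|x|)\chi_2(|x-y|R^{-1/4})$. Here $\chi_1=1$ on $[0.75,1.2]$ and is supported in $[0.7,1.3]$, while $\chi_2=1$ on $[0,1]$ and vanishes beyond $2$. The function $\sigma=Rs$ has bounded gradient. Take a Whitney cover of $\supp\chi\cap\{s>0\}$ by products $Q$ of two balls of radius $c\sigma$, with a partition of unity $\chi_Q$. Let $Q^*$ be a fixed dilate of $Q$ containing the doubles of its neighbors. For small $c$ the sets $Q^*$ lie in $\cT\cap\{s>0\}$ and have bounded overlap, and $R$ and $s$ vary on each by bounded factors.

Each component of $W$ satisfies $\hat\Delta_xW=\dv_xf_1+f_0$ with $|f_0|+|f_1|\le C(|W|+\cF)$, and likewise in $y$. Let $\Pi_x,\Pi_y$ be the $L^2$ projections onto harmonic functions on the two factors of $2Q$. Solving the Dirichlet problem in one variable and using Poincar\'e's inequality, we get
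\[
\|W-\Pi_xW\|_{2Q}+\|W-\Pi_yW\|_{2Q}\le C\sigma\||W|+\cF\|_{2Q}.
\]
So $W_Q=\Pi_x\Pi_yW$ is harmonic in each variable, and $W-W_Q$ obeys the same bound. Put $W'=\sum\chi_QW_Q$. On $Q$ we have $W'=W_Q+\sum\chi_{Q'}(W_{Q'}-W_Q)$. Interior estimates for harmonic functions now give
\begin{equation}\label{whitney}
\sigma^{-1}\|W'-W\|_Q+\sigma\big(\|\nabla W'\|_Q+\|\hat\Delta_xW'\|_Q+\|\hat\Delta_yW'\|_Q\big)\le C\||W|+\cF\|_{Q^*}.
\end{equation}

Let $P$ be the integral of $R^{-2}s^2|W|^2$ over $\{0.75\le|x|\le1.2,\ |x-y|\le R^{1/4}\}$. It is finite, since $K$ is defined beyond $s=0$. Also $P\ge c\int_{|x|>3/4}R^{-2}n^2$. Apply Proposition \ref{carleman} to the components of $\chi W'$. By \eqref{whitney}, and apart from the integral \eqref{source}, the sets $Q$ contribute to its right side as follows.
\begin{itemize}
\item Those with $Q^*$ inside the region defining $P$ contribute at most $CP$.
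\item Those with $Q^*$ meeting $\{|x|>1.2\}$ contribute nothing.
\item Those with $Q^*$ meeting $\{|x|<0.75\}$ contribute at most $C_\tau$. By \eqref{thick} they lie in a fixed compact part of the set in Lemma \ref{first}.
\item On the remaining sets, $|x-y|$ and $\sigma$ are comparable to $R^{1/4}$. They contribute at most $C\int R^{-4}|W|^2$, taken over the union of their dilates. By \eqref{decay} this is at most $C\int_{|x|>3/4}R^{-7/4}n^2\le CP$.
\end{itemize}
Since $N\sigma^2\le1$, the same quantities bound the error made by replacing $W'$ with $W$ on the left side. Thus
\[
NP\le CP+C\int_\cT R^{-2}s^2\cF^2+C_\tau .
\]
Fix $N\ge2C$. Then \eqref{Tn} and \eqref{source} prove (b), with $m=C\tau n/R$.
\end{proof}

\section{Recovery of coefficients}

From now on $N$ and $\tau$ are fixed, and constants may depend on them.

\begin{proof}[Proof of Proposition \ref{local} in case {\rm(L)}]
Take $\theta=1/10$, and let $k\to\infty$. On the shell $O_1=\{|\varphi|<1/100\}$ the function $R$ is comparable to $k^{-N}e^{-Nk(\theta-\varphi)}$. So $T_x$ is defined on all germs of $2$-solutions at $x\in O_1$, and
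\[
\|R^3m\|_{O_1}\le Ce^{-Nk(0.27-0.25)}\to0 .
\]
Along a subsequence $R^3m\to0$ almost everywhere. Solutions are $C^{1/2}$. Hence, by Theorem \ref{transfer}(b), for almost every $x$ the condition $u(x)=0$ implies $T_xu=0$.

By Lemma \ref{localsol}, near each point there are six $2$-solutions whose values form a basis. It follows that $Tu=au$, almost everywhere and so everywhere, for a $6\times6$ matrix function $a\in W^{1,6}_{loc}(O_1)$.

Apply Lemma \ref{localsol} at $x_0\in O_1$ with quadratic $\phi_1,\phi_2$. The fields $au_r$ are $1$-solutions, so by \eqref{dirac} their rescaled limit is free of curl and divergence. Thus if $a'$ is one of the four $3\times3$ blocks of $a(x_0)$, then $a'\Sigma$ is symmetric and trace free whenever $\Sigma$ is. The trace condition shows that the symmetric part of $a'$ is scalar. If its skew part is $\eta\times{}$, the symmetry condition becomes $\Sigma\eta=0$ for all $\Sigma$, so $\eta=0$.

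We may therefore regard $a$ as a $2\times2$ matrix of functions. The equation $\curl(au)=\cA_1au$ becomes
\[
\nabla a\times u=(\cA_1a-a\cA_2)u .
\]
Each block is skew on the left and scalar on the right, so both sides vanish. Hence $a$ is constant. It equals $I$ for $|x|>1$, and so $\cA_1=\cA_2$ in $O_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} in case {\rm(S)}]
Suppose that $e$ does not vanish identically on $O'\cap\{\varphi<\theta\}$ for any $\theta>0$. Then for each $\theta$ there is a largest permitted $k$. For this $k$ there is a point $x_*\in O'$ with
\begin{equation}\label{touch}
|e(x_*)|=R_*^4,\qquad R_*=R(x_*)>0 .
\end{equation}
By \eqref{eflat} we have $0<\varphi(x_*)<2\theta$, and $R_*\to0$ as $\theta\to0$. On the shell $O_*=\{|x_*|\le|x|\le5/4\}$ we have $R\le R_*$. For a smooth field $f$, write $f\equiv0$ if for every $l$
\[
\|f\|_{C^l(O_*)}\le C_lR_*^{4.4},
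\]
with $C_l$ independent of $\theta$. We will show that $e\equiv0$, which contradicts \eqref{touch}. We shall use the following consequence of Gronwall's inequality. Suppose that $f$ vanishes for $|x|>1$ and solves a fixed smooth linear ODE along the rays, with right side $\equiv0$. Then $f\equiv0$.

\emph{Step 1: the linearized equation.} We use the metric $g=g_2$ and write $\cA=\cA_2$. For a $2$-solution $u$, let $u'$ and $u''$ be the symmetric trace free parts of $\nabla u$ and $\nabla^2u$. By \eqref{dirac}, $\nabla u-u'$ is a pointwise linear function of $u$, and $\nabla u'-u''$ is one of $(u,u')$. Lemma \ref{localsol}, with polynomials of degree at most three, gives a space $\cV$ of $2$-solutions near $F(p)$ on which $u\mapsto(u,u',u'')(x)$ is bijective for each $x$ near $F(p)$. We may assume that $\tau$ was chosen small enough for this to hold on $O'$.

For $u\in\cV$ we can then write
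\[
v:=Tu-u=b_0u+b_1u'+b_2u'' .
\]
The coefficients are smooth on $O$, do not depend on $k$ or $\theta$, and vanish for $|x|>1$. If $u(x)=0$ and $u'(x)=0$, then $u$ vanishes to second order at $x$. So Theorem \ref{transfer}(b) gives $\|b_2\|_{O_*}\le CR_*^{9/2}$, and $\|v\|_{O_*}\le CR_*^{5/2}$ for each fixed $u$. Interpolation with fixed bounds for higher derivatives yields
\[
b_2\equiv0,\qquad e\otimes v\equiv0,\qquad e\otimes e\equiv0 .
\]
Put $\dot g=g_1-g_2$ and $\dot\cA=\cA_1-\cA_2$. On $1$-forms $*_2*_1=1+\frac12\tr\dot g-\dot g$, up to quadratic terms. Since $Tu$ is a $1$-solution,
\begin{equation}\label{linear}
\curl v-\cA v\equiv Lu,\qquad L=\dot\cA+\cA(\tfrac12\tr\dot g-\dot g).
\end{equation}
After dropping $b_2$, both sides are pointwise linear in $(u,u',u'')$, and we may compare coefficients. The algebraic conditions that arise are the same in every oriented orthonormal frame. So a field which satisfies them modulo $\equiv$ is $\equiv$ to its orthogonal projection onto the exact solutions.

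\emph{Step 2: the coefficient of $u''$.} Let $\zeta\in\C^3$ be a null vector, and take $u''=\zeta^{\otimes3}$ in the electric or the magnetic slot. For each block we get $\zeta\times b_1(\zeta\otimes\zeta)\equiv0$. An exact solution has $b_1(\zeta\otimes\zeta)=\beta(\zeta)\zeta$. Write $\zeta=(z_1^2-z_2^2,\ i(z_1^2+z_2^2),\ 2z_1z_2)$. Then $\beta$ is holomorphic and homogeneous of degree two on $\C^2\setminus\{0\}$. So it is a quadratic polynomial, that is, $\beta=\xi\cdot\zeta$. Consequently
\[
v\equiv d(i_\xi u)+bu,
\]
where $\xi$ is a $2\times2$ matrix of complex vector fields and $b$ is a bundle map. Both are independent of $\theta$ and vanish for $|x|>1$.

Let $Z=\re\xi_{11}$. The Lie derivative $\cL_Zu$ has the same form as $v$. It satisfies \eqref{linear} exactly, with $(\dot g,\dot\cA)$ replaced by $\cL_Z(g,\cA)$. Until the end of Step 3, we subtract $\cL_Zu$ from $v$ and $\cL_Z(g,\cA)$ from $(\dot g,\dot\cA)$. Then $\re\xi_{11}=0$, and $\dot g$ is still real.

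\emph{Step 3: the coefficients of $u'$ and $u$.} Put $\eta=\cA\xi$. Taking $u'=\zeta\otimes\zeta$ in \eqref{linear} gives $\zeta\times b\zeta\equiv(\eta\cdot\zeta)\zeta$, that is, $\zeta\times(b\zeta+\eta\times\zeta)\equiv0$. A matrix having every null vector as an eigenvector is scalar. So $bu\equiv au-\eta\times u$, where $a$ is a $2\times2$ matrix of functions vanishing for $|x|>1$.

We use the formula $\curl(\eta\times u)=(\dv u)\eta-(\dv\eta)u+\nabla_u\eta-\nabla_\eta u$. The coefficient of $u$ in \eqref{linear} then gives
\begin{equation}\label{zero}
L\equiv(\nabla a\times\cdot\,)+a\cA-\cA a+\cA(\dv\xi-\cL_\xi g)+O(\xi).
\end{equation}
Here $O(\xi)$ stands for a fixed smooth real linear bundle map applied to $\xi$. Denote the symmetric trace free part by a subscript $0$. Taking this part of each block in \eqref{zero}, we get
\[
(\cL_{\xi_{\alpha\beta}}g)_0\equiv\delta_{\alpha\beta}\,\dot g_0+O(\xi).
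\]
The real part of the $11$ entry gives $\dot g_0\equiv O(\xi)$. Hence $(\cL_{\xi_{\alpha\beta}}g)_0\equiv O(\xi)$ for all $\alpha,\beta$.

Conformal Killing fields on $\R^3$ are polynomials of degree at most two. It follows that the third derivatives of any vector field $Y$ are linear combinations of the second derivatives of $(\cL_Yg)_0$ and the $2$-jet of $Y$. So the $2$-jet of $\xi$ solves a real linear ODE along the rays with right side $\equiv0$, and $\xi\equiv0$. The skew part of \eqref{zero} now gives $\nabla a\equiv0$. Thus $a\equiv0$ and $L\equiv0$.

This means that $\dot g\equiv2cg$ and $\dot\cA\equiv-c\cA$ for a real function $c$. By \eqref{norm} we have $|\det\cA_j|=\omega^2$. So $\re\tr(\cA^{-1}\dot\cA)\equiv0$, both before and after the subtraction in Step 2. Hence $c\equiv0$.

\emph{Step 4: the coordinates.} For the original differences we have shown that $(\dot g,\dot\cA)\equiv\cL_Z(g,\cA)$. Both metrics are written in geodesic polar coordinates, with $r=|w|$. So $\dot g(\partial_r,\cdot)=0$ by the Gauss lemma. With angular indices $\alpha,\beta$ this gives
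\[
\partial_rZ^r\equiv0,\qquad g_{\alpha\beta}\partial_rZ^\beta+\partial_\alpha Z^r\equiv0 .
\]
Therefore $Z\equiv0$ and $e\equiv0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
Let $U\subset\Omega_1=\Omega_2$ be the component containing $B_1$ of the interior of the set where the coefficients agree. If $f$ is supported in $B_1$, then $(G_1-G_2)f$ vanishes in $U$, by Lemma \ref{green} and unique continuation. If $f$ is supported in $U$, then $(G_1-G_2)f$ vanishes in $B_1$ by symmetry, and hence in $U$. So $G_1=G_2$ on $U\times U$.

If $U\ne\Omega_1$, there is a small geodesic ball in $U$ whose boundary contains a point $p\in\Omega_1\setminus U$. By Proposition \ref{local} the coefficients agree near $p$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
In this proof $f$ ranges over smooth sources supported in $B_1$. The values of $G_jf$ at two distinct points $x,x'\in\Omega_j\setminus\overline B_1$ can be prescribed freely. To see this, suppose that $a\cdot G_jf(x)+a'\cdot G_jf(x')=0$ for all $f$. Then $a\cdot G_j(x,\cdot)+a'\cdot G_j(x',\cdot)$ vanishes in $B_1$, and so in $\Omega_j\setminus\{x,x'\}$. By \eqref{reproduce}, $a\cdot u(x)=0$ for every solution $u$ near $x$. So $a=0$ by Lemma \ref{localsol}, and likewise $a'=0$.

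Consider all isomorphisms $F$ between open subsets of $\Omega_1\setminus\overline B_1$ and $\Omega_2\setminus\overline B_1$ such that
\begin{equation}\label{match}
F^*G_2f=G_1f\quad\text{for all }f .
\end{equation}
By the previous paragraph, any two of them agree on their common domain, and so do their inverses. One of them is the identity on $U_0\setminus(\overline B_0\cup\overline B_1)$. Their union, extended by the identity on $U_0$, is thus a single injective isomorphism $F$. Let $U$ be the component of its domain containing $B_1$. As in the proof of Theorem \ref{thmL}, $F^*G_2=G_1$ on $(U\setminus\overline B_0)^2$.

Suppose that $U\ne\operatorname{int}\hat M_1$. Choose a small geodesic ball $B\subset U$ and a point $p\in\partial B\setminus U$ interior to $\hat M_1$. Along a sequence in $B$ tending to $p$, the map $F$ converges to some $p_2\in\hat M_2$, and $dF$ converges to a linear isometry. The fields $G_2f$ are smooth up to $\partial\hat M_2$, where their electric parts are normal. The values $G_1f(p)$ are arbitrary, so \eqref{match} shows that $p_2$ is an interior point. It lies outside $\overline B_0\cup\overline B_1$ because $F$ is injective. After shrinking $B$ towards $p$ we can apply Proposition \ref{local}. The resulting extension satisfies \eqref{match} by unique continuation. So $p\in U$, which is a contradiction.

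The same argument applies to $F^{-1}$. Hence $F$ is an isometry between the interiors of $\hat M_1$ and $\hat M_2$. It preserves the distance to the boundary and the normal geodesics, so it extends to a diffeomorphism of the closed manifolds. Being the identity on $U_0$, it maps $M_1$ onto $M_2$ and fixes $\Gamma'$.

Finally fix $z_0\in\Gamma$. For any other $z\in\Gamma$ we may choose $\Gamma'$ to contain $z_0$ and $z$. All isometries obtained in this way agree on a boundary neighborhood of $z_0$, and therefore coincide. So $F|_\Gamma=\mathrm{id}$. Undoing the normalization \eqref{norm} gives the factor $c$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

In a radial medium the transverse electric and transverse magnetic modes separate; see for instance \cite{QNMQ}. We reduce the two families to the vacuum by different Liouville transformations.

\begin{proof}[Proof of Theorem \ref{thmC}]
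Regard $\eps$ and $\mu$ as maps from $1$-forms to $2$-forms, so that the equations are $dE=i\omega\mu H$ and $dH=-i\omega\eps E$. Use polar coordinates on $(0,1]\times S^2$, and let $dS$ and $*_S$ belong to the unit sphere. We take
\[
\eps\,dr=\eps_r(r)\,dS,\qquad\eps\,\alpha=-\eps_t(r)\,dr\wedge*_S\alpha\quad\text{for tangential }\alpha,
\]
and similarly for $\mu$. The vacuum has $\eps_r=\mu_r=r^2$ and $\eps_t=\mu_t=1$.

Let $Y$ be a spherical harmonic with eigenvalue $\Lambda>0$; constant $Y$ gives no solutions. The modes are those with $E=e(r)*_SdY$ and those with $H=h(r)*_SdY$. Their equations are
\begin{equation}\label{modes}
(e'/\mu_t)'+\omega^2\eps_te=\Lambda e/\mu_r,\qquad(h'/\eps_t)'+\omega^2\mu_th=\Lambda h/\eps_r .
\end{equation}
Let $a$ be a real function such that $a-1\in C_c^\infty((0,1))$ is small and nonzero. Define
\[
y=ae^{i\omega r},\qquad z=\frac{y'}{i\omega a^2}=be^{i\omega\beta},
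\]
where $b-1$ and $\beta-r$ are real, small and compactly supported in $(0,1)$. Put
\[
(\mu_r,\mu_t)=a^2(r^2,1),\qquad(\eps_r,\eps_t)=b^2(\beta^2/\beta',\beta').
\]
If the two tensors were proportional we would have $\beta=r\beta'$. Then $\beta=r$, and so $a'=0$, which is false.

We have $y'=i\omega\mu_tz$ and $\re(z\bar y)=1$. Differentiation gives $\re(z'\bar y)=0$, so $z'$ is an imaginary multiple of $y$. Since $\im(z'\bar z)=\omega b^2\beta'$, it follows that $z'=i\omega\eps_ty$. Thus $y$ and $z$ solve the two equations \eqref{modes} with $\Lambda=0$.

The substitutions $e=a\,f(r)$ and $h=b\,f(\beta)$ turn each equation in \eqref{modes} into one of the form
\[
f''(\varrho)+q(\varrho)f(\varrho)=\Lambda\varrho^{-2}f(\varrho),
\]
with $q$ independent of $\Lambda$. In both cases $f=e^{i\omega\varrho}$ is a solution for $\Lambda=0$, so $q=\omega^2$. This is the vacuum equation. The substitutions are the identity near $r=0$ and $r=1$. So the modes of the two media correspond, with equal Cauchy data. The Cauchy data set is closed by the Fredholm property, and by rotation invariance it is the closed span of the data of the modes. The two sets therefore coincide.
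\end{proof}

\begin{remark}
Theorem \ref{thmL} can fail for $C^{\Gamma_1,\Gamma_2}$ with disjoint sets, as in the scalar problem \cite{DKN}. Let $M=[0,1]\times\mathbb T^2$ be flat, with $\Gamma_1$ and $\Gamma_2$ its two ends. Take $\mu=1$ and $\eps=\eps(x_1)$ with $\im\eps>0$, so that there is no resonance. The tangential components of each Fourier mode satisfy two systems of the form $e'=p(x_1)h$, $h'=q(x_1)e$. If $\mathsf T$ is the transfer matrix and $e(1)=0$, then $e(0)=-\mathsf T_{12}h(1)$. Replacing $\eps(x_1)$ by $\eps(1-x_1)$ replaces $\mathsf T$ by $J\mathsf T^{-1}J$, where $J=\operatorname{diag}(1,-1)$. Since $\det\mathsf T=1$, this leaves $\mathsf T_{12}$ unchanged, and hence also $C^{\Gamma_1,\Gamma_2}$.
\end{remark}

\section{Appendix}

Here we prove the three lemmas left over from Section \ref{sec:red}.

\begin{proof}[Proof of Lemma \ref{small}]
Write $\|v\|_\Lambda=\|e^{\Lambda\psi}v\|$ and $D=d+\delta$, in the metric for which $\psi$ is a Carleman weight. Our definition is H\"ormander's bracket condition for the Laplacian. So $\Lambda^{3/2}\|f\|_\Lambda\le C\|\Delta f\|_\Lambda$ for large $\Lambda$ and smooth functions $f$ supported near $\supp\chi$; see \cite[Theorem 28.2.3]{Ho}.

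Let $v\in H^1$ be a form supported in $\supp\chi$, and let $J$ be mollification at scale $\eta/\Lambda$. By ellipticity of $D$,
\[
\|v-Jv\|_\Lambda\le C\eta\Lambda^{-1}\|\nabla v\|_\Lambda\le C\eta(\Lambda^{-1}\|Dv\|_\Lambda+\|v\|_\Lambda).
\]
The kernels of $\nabla J$ and $D[D,J]$ are $O_\eta(\Lambda^4)$ and are supported within $\eta/\Lambda$ of the diagonal. The operator $D^2$ differs from the componentwise $-\Delta$ by first order terms. So the identity $D^2Jv=DJDv+D[D,J]v$ gives $\|\Delta Jv\|_\Lambda\le C_\eta\Lambda(\|Dv\|_\Lambda+\|v\|_\Lambda)$. Choosing $\eta$ small and then $\Lambda$ large, we obtain $\Lambda^{1/2}\|v\|_\Lambda\le C\|Dv\|_\Lambda$.

Take $v=\chi u$ and absorb the potential in \eqref{dirac}. If $\chi=1$ and $\psi\ge\alpha\geq0$ on $X'$, then
\[
e^{\Lambda\alpha}\|u\|_{X'}\le C(e^\Lambda\|u\|_{X_0}+\|u\|_X).
\]
After increasing $C$ this holds for all $\Lambda\ge0$. Optimizing in $\Lambda$ proves (a).

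On a coordinate annulus, $e^{-\gamma|x|}$ is a Carleman weight for large $\gamma$. Applying (a) to increasing affine functions of this weight gives the three balls inequality. A chain of balls then proves the first part of (b). For the second part, let the inner radius of the annulus tend to the radius of $X_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{localsol}]
After dilation to the unit ball the frequency is $r\omega$, and the coefficients tend to constants. Solve $\delta(\eps\,d\phi_1^r)=\delta(\mu\,d\phi_2^r)=0$ with boundary values $\phi_1,\phi_2$. Then $\phi_j^r\to\phi_j$ in $H^1$. By the Poincar\'e and Lax--Milgram lemmas, there is a uniformly bounded linear map $P_\eps$ from closed $L^2$ $2$-forms to $L^2$ $1$-forms with $dP_\eps\beta=\beta$ and $\delta(\eps P_\eps\beta)=0$. Define $P_\mu$ in the same way. For small $r$ a Neumann series solves
\[
E=d\phi_1^r+ir\omega P_\eps(\mu*H),\qquad H=d\phi_2^r-ir\omega P_\mu(\eps*E)
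\]
among $L^2$ pairs with $\delta(\eps E)=\delta(\mu H)=0$. These fields solve Maxwell's equations and converge in $L^2$. The interior estimates give the stated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{boundary}]
Use boundary normal coordinates centered at a point of $\Gamma'$, with $M_j=\{x_3\ge0\}$ and $g_j=g_j'+dx_3^2$. Let $\gamma_j=\eps_j\sqrt{\det g_j}\,g_j^{-1}$. Suppose that the derivatives of the two media of order less than $l$ agree on $\Gamma'$. We show that those of order $l$ agree. In case (L) only $l=0$ is needed. For $x_3>0$ write $\gamma_2-\gamma_1=x_3^l(\dot\gamma+o(1))$ as $x\to0$.

Let $\beta\ge0$ be a nonzero test function in $\{x_3<0\}$, and let $J=(0,0,\partial_1^l\beta)$, regarded as a $2$-form. Put $f_r=r^{-3/2}(J(\cdot/r),0)$ and $u_r=G_1f_r$. The bound \eqref{Gbound} is already available for $G_1$, and it gives $|u_r(x)|\le Cr^{l+3/2}|x|^{-3-l}$ for $|x|\ge Cr$. Let $\chi$ be a fixed cutoff at the origin, and put $v_r=\chi u_r-G_2f_r$. Then
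\[
(\cM_2+S)v_r=(\cM_2-\cM_1)\chi u_r+[\cM_1,\chi]u_r=O_{L^2}(r^l).
\]
So $\|v_r\|\le Cr^l$. By Lemma \ref{green}, $v_r=0$ in the cap near the origin.

Along a subsequence, $r^{3/2}u_r(r\,\cdot)$ and $r^{3/2-l}v_r(r\,\cdot)$ converge weakly on compact sets to fields in $L^2(\R^3)$. The limits are curl free. Write their electric parts as $\nabla\phi$ and $\nabla\psi$, with $\psi=0$ for $x_3\le0$. Taking divergences in the equations gives
\begin{gather*}
i\omega\dv(\gamma_1(0)\nabla\phi)=\dv J\quad\text{in }\R^3,\\
\dv(\gamma_2(0)\nabla\psi)=\dv(x_3^l\dot\gamma\nabla\phi)\quad\text{in }\{x_3>0\},
\end{gather*}
where $\gamma_2(0)$ is the limit from $x_3>0$.

Take the Fourier transform in $(x_1,x_2)$, and write $|\xi|_j=|\xi|_{g_j'(0)}$ and $\zeta_j=(i\xi,-|\xi|_j)$. For $x_3>0$ we have $\hat\phi=c(\xi)e^{-x_3|\xi|_1}$, where $c(\xi)$ is a nonzero constant times $\xi_1^l\int e^{-i\xi\cdot x'+x_3|\xi|_1}\beta\,dx$. So $c(\xi)\ne0$ for small $\xi$ with $\xi_1\ne0$. Test the equation for $\hat\psi$ against $e^{-x_3|\xi|_2}$. In the weak form the term containing $\hat\psi$ vanishes, since $\hat\psi(\xi,0)=0$. The weak form is valid for test functions that do not vanish on $x_3=0$, because the divergence equation for $v_r$ holds across the interface and both fluxes vanish in the cap. By homogeneity we get
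\[
\dot\gamma(\zeta_1,\overline\zeta_2)=0\quad\text{for all }\xi .
\]
Sources $(0,J)$ give the same identity with $\mu$ in place of $\eps$.

For $l=0$ the identity says that $\eps_1\sqrt{\det g_1}\,|\xi|_1=\eps_2\sqrt{\det g_2}\,|\xi|_2$. This settles case (L). In case (S) it gives $g_2'=c^2g_1'$, $\eps_1=c\eps_2$ and $\mu_1=c\mu_2$ with $c>0$. Then $c=1$ by \eqref{norm}.

For $l\ge1$, let dots denote the coefficients of $x_3^l$ in the differences. The identity becomes
\[
(2\dot\eps/\eps+\tr\dot g)|\xi|^2=\dot g(\xi^\sharp,\xi^\sharp).
\]
So $\dot g=cg'$ with $c$ real, and $\dot\eps/\eps=\dot\mu/\mu=-c/2$. By \eqref{norm} again, $c=0$.
\end{proof}

\end{document}
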